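\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Div}{\operatorname{div}}

\title{Sharp Area Bounds for Convex Boundaries under Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M^n$ be a compact Riemannian manifold with nonnegative Ricci curvature whose boundary has all principal curvatures at least $1$. X.~Wang conjectured that $|\partial M|\le|\mathbb S^{n-1}|$. We prove this in dimensions $n=4,5,6$, in the stronger form
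$$
\int_{\partial M}H\,dA\le(n-1)\,|\mathbb S^{n-1}|,
$$
where $H$ is the mean curvature. Equality holds only for the Euclidean unit ball. It follows that the unit ball also has the largest volume in this class.

In every dimension $n\ge4$ we prove
$$
|\partial M|<\sqrt n\,|\mathbb S^{n-1}|.
$$
The sharp constant for $n\ge7$ is not obtained.
\end{abstract}

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 53C20, 53C21; Secondary 53C24, 53C65.

\smallskip
\noindent\textbf{Keywords.}
Ricci curvature, convex boundary, area comparison, total mean curvature, Wang's conjecture.

\section{Introduction}

Let $(M^n,g)$ be a smooth, compact, connected Riemannian manifold with nonempty boundary $\Sigma$. Let $\nu$ be the outward unit normal, $\II$ the second fundamental form, and $H=\operatorname{tr}\II$. Our sign convention gives $H=n-1$ for the Euclidean unit ball $\B^n$. We consider the curvature conditions
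\begin{equation}\label{eq:hyp}
 \Ric\ge0\quad\text{in }M,
 \qquad
 \II\ge g|_\Sigma\quad\text{on }\Sigma.
\end{equation}

These conditions are a boundary analogue of a positive lower Ricci bound on a closed manifold, and several comparison theorems have counterparts under them. The inradius is at most $1$ \cite{Li}. The volume satisfies $n|M|\le|\Sigma|$ \cite{HeintzeKarcher,Ros}. The first nonzero eigenvalue of the Laplacian of $\Sigma$ is at least $n-1$ \cite{Xia}. Compactness itself follows from completeness \cite{YanZhu}. Wang \cite{Wang} conjectured the counterpart of Bishop's volume theorem, namely that \eqref{eq:hyp} implies
\begin{equation}\label{eq:wang}
 |\Sigma|\le|\Sph^{n-1}|.
\end{equation}

The conjecture holds for $n=2$ by Gauss--Bonnet, and for $n=3$ by the eigenvalue bound and Hersch's inequality; see \cite{Wang}. It also holds when the sectional curvature of $M$ is nonnegative, because the Gauss equation then gives $\Ric_\Sigma\ge n-2$ and Bishop's theorem applies to $\Sigma$. Related Liouville theorems under this stronger hypothesis are proved in \cite{GuoHangWang}. Under \eqref{eq:hyp} alone, the Gauss equation gives no lower bound for $\Ric_\Sigma$. To our knowledge, \eqref{eq:wang} has been open in every dimension $n\ge4$.

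Our argument has parallels with the method of Jin \cite{Jin} for convex domains $\Omega\subset\mathbb R^n$. When the Gauss--Kronecker curvature is at least $1$, that method gives
\[
 |\partial\Omega|\le\operatorname{Cap}_{\frac{n+1}2}(\Omega)\le|\Sph^{n-1}|.
\]
The curvature bound enters through a first-variation inequality for the level sets of a potential. The unknown gradient in that inequality is then eliminated by convexity and a flux identity. The constant $|\Sph^{n-1}|$ comes from the asymptotics of the potential, not from the degree of the Gauss map. In the setting of \eqref{eq:wang}, there is no Gauss map.

The propagation of curvature to the level sets used in \cite{Jin} is a Euclidean result. We take as potential the distance from a point of $\Sigma$, whose level sets meet $\Sigma$ and so detect its curvature directly. The flux is estimated ray by ray through Jacobian comparison, as in the normal-ray part of \cite{Jin}. This leads to the following sharp result.

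\begin{theorem}\label{thm:sharp}
Let $n\in\{4,5,6\}$ and let $(M^n,g)$ satisfy \eqref{eq:hyp}. Then
\begin{equation}\label{eq:sharp}
 |\Sigma|\le\frac1{n-1}\int_\Sigma H\,dA\le|\Sph^{n-1}|.
\end{equation}
The second inequality is an equality if and only if $M$ is isometric to $\B^n$.
\end{theorem}

\begin{corollary}\label{cor:volume}
In the setting of Theorem~\ref{thm:sharp}, one has $|M|\le|\B^n|$, with equality only for $\B^n$.
\end{corollary}

The bound on $\II$ cannot be weakened to $\II\ge0$ and $H\ge n-1$. The product of a small ball in $\mathbb R^{n-1}$ with a long circle satisfies these weaker conditions and has arbitrarily large boundary area.

The proof of Theorem~\ref{thm:sharp} integrates over pairs of boundary points, with weights that depend on the length of the joining chord and its angles with $\Sigma$. We take this device from the work of Chen, Ghomi and Wang \cite{ChenGhomiWang} on the Cartan--Hadamard conjecture; earlier chord methods are due to Croke \cite{Croke} and to Kloeckner and Kuperberg \cite{KloecknerKuperberg}. In \cite{ChenGhomiWang}, an upper bound on sectional curvature yields a lower bound on area. Here only the trace of the Hessian of the distance is controlled, so we use the nonlinear operator $\Div\bigl(\nabla d/\sqrt{1-|\nabla d|^2}\bigr)$ on $\Sigma$, which involves exactly that trace.

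We do not settle the conjecture for $n\ge7$. In all dimensions, however, we prove it up to a factor $\sqrt n$.

\begin{theorem}\label{thm:all}
Let $n\ge4$ and let $(M^n,g)$ satisfy \eqref{eq:hyp}. Then
\begin{equation}\label{eq:all}
 |\Sigma|\le\frac n2\left(\frac{n-1}n\right)^{n/2}|\Sph^n|
 <\sqrt n\,|\Sph^{n-1}|.
\end{equation}
\end{theorem}

Here the potential solves a Robin problem, and the rays are geodesics of a conformal metric built from it. As in \cite{Jin}, the exponent is chosen so that the gradient of the potential drops out of the curvature inequality. The conformal comparison itself is known: it is a form of the weighted comparison of Wylie and Yeroshkin \cite{WylieYeroshkin}, and the exponent is the critical one in the spectral Bishop--Gromov theorem of Antonelli and Xu \cite{AntonelliXu}. What we add is the choice of potential, which converts boundary convexity into interior curvature.

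Section~\ref{sec:prelim} collects facts about chords and proves the flux inequality. Section~\ref{sec:div} contains the divergence estimate on $\Sigma$. In Section~\ref{sec:sharp} we construct weights that combine the two and prove Theorem~\ref{thm:sharp}. Theorem~\ref{thm:all} is proved in Section~\ref{sec:all}.

\section{Preliminaries}\label{sec:prelim}

From now on \eqref{eq:hyp} holds and $m=n-1\ge3$. The symbols $\nabla$ and $\Div$ refer to $\Sigma$, while $\bar\nabla$ and $\bar\Delta$ refer to $M$. The length distance of $M$ is denoted by $d$.

We use the following theorem of Ros \cite[Theorem~1]{Ros}: a compact manifold with $\Ric\ge0$ and $H>0$ satisfies $n|M|\le\int_\Sigma m/H\,dA$, with equality only for Euclidean balls. Since $H\ge m$, it gives
\begin{equation}\label{eq:ros}
 n|M|\le|\Sigma|,
 \qquad\text{with equality only if }M\text{ is isometric to }\B^n.
\end{equation}

\subsection{Chords and boundary angles}

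Since $\Sigma$ is strictly convex, every shortest curve in $M$ is a geodesic whose interior avoids $\Sigma$, and nonconstant geodesics of $M$ meet $\Sigma$ transversally; see \cite[Chapter~3]{PSU}. A \emph{chord} is a unit-speed minimizing geodesic $\gamma:[0,\ell]\to M$ joining distinct points $x,y\in\Sigma$. Set
\[
 c_0=-\langle\gamma'(0),\nu(x)\rangle,
 \qquad
 c=\langle\gamma'(\ell),\nu(y)\rangle.
\]
There is a constant $C=C(M)$ such that every chord satisfies
\begin{equation}\label{eq:angle}
 C^{-1}\ell\le c_0,\,c\le1.
\end{equation}
Indeed, a short chord is nearly tangent to $\Sigma$. The signed distance to $\Sigma$, taken negative inside, then has second derivative at least $1/2$ along it, so $c_0,c\ge\ell/4$. For the remaining chords, \eqref{eq:angle} follows from transversality and compactness.

Fix $x\in\Sigma$ and put $d_x=d(x,\cdot)|_\Sigma$. For a chord $\gamma$ from $x$ to $y$ and $0<\varepsilon<\ell$, consider Calabi's barrier
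\begin{equation}\label{eq:barrier}
 \rho_\varepsilon=\varepsilon+d(\gamma(\varepsilon),\cdot).
\end{equation}
It is smooth near $y$, because $\gamma|_{[\varepsilon,\ell]}$ is the unique minimizer between its endpoints and has no conjugate points. Moreover $\rho_\varepsilon\ge d_x$ on $\Sigma$, with equality at $y$. Taking $\ell-\varepsilon$ small and locally fixed gives barriers with locally uniformly bounded Hessians. Hence $d_x$ is locally semiconcave on $\Sigma\setminus\{x\}$, and in particular twice differentiable almost everywhere.

If $d_x$ is differentiable at $y$, the barrier shows that
\begin{equation}\label{eq:gradient}
 \gamma'(\ell)=\nabla d_x+c\,\nu,
 \qquad
 c=\sqrt{1-|\nabla d_x|^2}.
\end{equation}
The chord from $x$ to $y$ is then unique. Thus $c$ and $c_0$ are defined almost everywhere on $\Sigma\times\Sigma$, and $c_0(x,y)=c(y,x)$. In $\B^n$ one has $c=c_0=d/2$.

\subsection{Flux inequality along rays}

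Let $S_x^+$ be the open hemisphere of inward unit vectors at $x$, and write $c_0(v)=-\langle v,\nu(x)\rangle$. Let $U_x\subset S_x^+$ be the set of initial velocities of chords, and let $\ell(v)$ be the length of the chord with initial velocity $v$. Denote by $J(v,s)$ the Jacobian of $\exp_x$ in polar coordinates. By Bishop's comparison, $J(v,s)/s^m$ is nonincreasing and at most $1$ for $v\in U_x$ and $0<s\le\ell(v)$.

\begin{lemma}\label{lem:flux}
Let $\chi:[0,1]\to(0,\infty)$ be continuous. For every $x\in\Sigma$,
\begin{equation}\label{eq:flux}
 \int_\Sigma\frac{c\,\chi(c_0)}{d_x^{\,m}}\,dA
 \le\int_{S_x^+}\chi(c_0(v))\,dv.
\end{equation}
Equality holds if and only if $U_x$ has full measure in $S_x^+$ and, for almost every $v$, $J(v,s)=s^m$ on $(0,\ell(v)]$.
\end{lemma}

\begin{proof}
By transversality, the map sending $v\in S_x^+$ to the exit point of its geodesic is smooth on the open set where the exit time is finite. The orthogonal projection from $T_y\Sigma$ to $\gamma'(\ell)^\perp$ has Jacobian $c$. Hence the exit map has Jacobian $J(v,\ell(v))/c$ at $v\in U_x$. Almost every point of $\Sigma$ has exactly one preimage in $U_x$, so the area formula gives
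\[
 \int_\Sigma\frac{c\,\chi(c_0)}{d_x^{\,m}}\,dA
 =\int_{U_x}\chi(c_0(v))\,\frac{J(v,\ell(v))}{\ell(v)^m}\,dv.
\]
Both assertions now follow from Bishop's comparison.
\end{proof}

\section{The boundary divergence estimate}\label{sec:div}

We call a nonnegative function $\psi\in C^1(0,\infty)$ \emph{admissible} if $\psi(t)+t|\psi'(t)|=O(t^{3-m})$ as $t\downarrow0$. For such a function, define
\begin{equation}\label{eq:I}
 I(t,c)=\psi(t)\left(m-1+\frac1{c^2}-\frac m{2tc}\right)
 -\frac{\psi'(t)}2\left(\frac1c-c\right).
\end{equation}
The variable $t$ will always be half the length of a chord.

\begin{theorem}\label{thm:div}
For every $x\in\Sigma$, the inequality
\begin{equation}\label{eq:div}
 \Div\left(\frac{\nabla d_x}{c}\right)
 \le\frac m{c\,d_x}-(H-1)-\frac1{c^2}
\end{equation}
holds in the sense of distributions on $\Sigma\setminus\{x\}$. Consequently, for every admissible $\psi$,
\begin{equation}\label{eq:div-int}
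 \int_\Sigma I(d_x/2,c)\,dA
 +\int_\Sigma\psi(d_x/2)\,(H-m)\,dA\le0.
\end{equation}
Both inequalities are equalities for $\B^n$.
\end{theorem}

\begin{proof}
We first prove \eqref{eq:div} at a point $y$ where $d_x$ is twice differentiable. By \eqref{eq:gradient}, there is an orthonormal basis $e_1,\dots,e_m$ of $T_y\Sigma$ with $\nabla d_x=\sqrt{1-c^2}\,e_1$. In this basis,
\begin{equation}\label{eq:operator}
 c\,\Div\left(\frac{\nabla d_x}c\right)
 =\frac1{c^2}\nabla^2d_x(e_1,e_1)+\sum_{i=2}^m\nabla^2d_x(e_i,e_i).
\end{equation}
The barrier \eqref{eq:barrier} touches $d_x$ from above at $y$, so on $T_y\Sigma$ we have
\[
 \nabla^2d_x\le\nabla^2\rho_\varepsilon
 =\bar\nabla^2\rho_\varepsilon-c\,\II.
\]
Write $e_1=\sqrt{1-c^2}\,\gamma'(\ell)+cE_1$. Then $E_1,e_2,\dots,e_m$ is an orthonormal basis of $\gamma'(\ell)^\perp$. Since $\gamma'(\ell)$ lies in the kernel of $\bar\nabla^2\rho_\varepsilon$, Laplacian comparison gives
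\[
 \frac1{c^2}\bar\nabla^2\rho_\varepsilon(e_1,e_1)
 +\sum_{i=2}^m\bar\nabla^2\rho_\varepsilon(e_i,e_i)
 =\bar\Delta\rho_\varepsilon\le\frac m{\ell-\varepsilon}.
\]
The same weighted trace of $\II$ equals
\[
 H+\left(\frac1{c^2}-1\right)\II(e_1,e_1)\ge H-1+\frac1{c^2}.
\]
Substituting into \eqref{eq:operator} and letting $\varepsilon\downarrow0$ gives \eqref{eq:div} at $y$.

Next we pass to distributions. In local coordinates, semiconcavity implies that $\partial d_x$ has locally bounded variation and that the singular part of its derivative is negative semidefinite. The vector field in \eqref{eq:div} is $\mathcal A(y,\partial d_x)$, where
\[
 \mathcal A(y,\xi)=-\partial_\xi\sqrt{1-|\xi|_g^2}.
\]
The matrix $\partial_\xi\mathcal A$ is symmetric and positive definite on the convex set $\{|\xi|_g<1\}$. By \eqref{eq:angle}, $\partial d_x$ stays locally in a compact subset of this set. We may therefore apply the chain rule for $BV$ functions \cite[Theorem~3.96]{AFP}. The singular part of the divergence is the contraction of the singular part of the Hessian with $\partial_\xi\mathcal A$, or, on the jump set, with its average over a segment. It is thus nonpositive. The absolutely continuous part is given by \eqref{eq:operator}, which proves \eqref{eq:div}.

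Finally, test \eqref{eq:div} with $\psi(d_x/2)\,\zeta(d_x/\varepsilon)$, where $\zeta$ is a smooth cutoff with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By \eqref{eq:angle} and admissibility, the term containing $\zeta'$ is $O(\varepsilon^{1-m})$ on a set of area $O(\varepsilon^m)$. All other terms are $O(d_x^{1-m})$, which is integrable on $\Sigma$. Letting $\varepsilon\downarrow0$, we obtain
\[
 -\int_\Sigma\frac{\psi'(d_x/2)}2\,\frac{1-c^2}c\,dA
 \le\int_\Sigma\psi(d_x/2)\left(\frac m{c\,d_x}-H+1-\frac1{c^2}\right)dA.
\]
This is \eqref{eq:div-int}. For $\B^n$, the function $d_x$ is smooth away from $x$ and every comparison above is an equality.
\end{proof}

In dimension four, a single pole and H\"older's inequality already suffice.

\begin{remark}\label{rem:four}
Let $m=3$ and put $X=\int_\Sigma c^{-2}\,dA$. Apply \eqref{eq:div-int} with $\psi=1$, then H\"older's inequality, and then \eqref{eq:flux} with $\chi=1$:
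\[
 \int_\Sigma(H-1)\,dA+X
 \le3\int_\Sigma\frac{dA}{c\,d_x}
 \le3X^{2/3}\left(\int_\Sigma\frac{c\,dA}{d_x^3}\right)^{1/3}
 \le3X^{2/3}\left(\frac{|\Sph^3|}2\right)^{1/3}.
\]
The last expression is at most $X+2|\Sph^3|$. Hence $\int_\Sigma(H-1)\,dA\le2|\Sph^3|$, which implies \eqref{eq:sharp} for $n=4$.
\end{remark}

\section{Sharp area and total-mean-curvature bounds}\label{sec:sharp}

\subsection{The weights}

We now choose $\psi$ and $\chi$ so that the unknown angles can be eliminated pointwise.

\begin{lemma}\label{lem:weights}
Let $m\in\{3,4,5\}$. There exist an admissible function $\psi>1/m$ and a continuous function $\chi:[0,1]\to(0,\infty)$ such that
\begin{equation}\label{eq:weights}
 I(t,c)+I(t,c_0)+\frac{c\,\chi(c_0)+c_0\,\chi(c)}{(2t)^m}\ge2
\end{equation}
for all $t>0$ and $c,c_0\in(0,1]$. Equality holds if and only if $c=c_0=t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:weights} for $m=3,5$]
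In both cases take $\chi=2$. For $m=3$, take $\psi=\frac12$. Then
\[
 I(t,c)+\frac{2c}{(2t)^3}-1
 =\frac1{2c^2}-\frac3{4tc}+\frac c{4t^3}
 =\frac{(c-t)^2(c+2t)}{4c^2t^3}.
\]
For $m=5$, take $\psi=\frac14+\frac1{8t^2}$. With $q=c/t$,
\begin{align*}
 I(t,c)+\frac{2c}{(2t)^5}-1
 &=\frac{2-5q+4q^2-q^3}{8c^2}+\frac{2-3q+q^3}{16c^2t^2}\\
 &=\frac{(c-t)^2\bigl(c+2t(1-ct+2t^2)\bigr)}{16c^2t^5}.
\end{align*}
Here $1-ct+2t^2>0$ because $c\le1$. Adding the same identity with $c_0$ in place of $c$ proves the lemma in these two cases.
\end{proof}

For $m=4$, the weights are defined through an ordinary differential equation.

\begin{lemma}\label{lem:ode}
There is a function $f\in C^\infty[0,1]$ satisfying
\begin{equation}\label{eq:ode}
 (1-t^2)f''+\left(\frac4t-8t\right)f'-16f=-8t.
\end{equation}
It has $f(1)=\frac12-\frac14f'(1)$, and on $[0,1]$ it obeys
\begin{gather}
 \frac t2-\frac{t^2}4\le f'\le\frac27,
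 \qquad tf''\le f',\label{eq:ode-der}\\
 \frac{1+2t}7\le f\le\frac{13}{48}+\frac{t^2}4-\frac{t^3}{12}.\label{eq:ode-val}
\end{gather}
\end{lemma}

\begin{proof}
The points $0$ and $1$ are regular singular, with exponents $\{0,-3\}$ and $\{0,-1\}$ respectively. At either endpoint, the power series method gives exactly one analytic solution for each prescribed endpoint value. These two families are affine lines in the two-dimensional affine space of solutions on $(0,1)$.

If the lines were parallel, there would be a nonzero solution $h$ of the homogeneous equation that is smooth on $[0,1]$. That equation can be written as
\[
 \bigl(t^4(1-t^2)^2h'\bigr)'=16t^4(1-t^2)h.
\]
Multiplying by $h$ and integrating gives $h=0$. The lines therefore meet, and $f$ exists. Evaluating \eqref{eq:ode} at the endpoints gives $f'(0)=0$ and the formula for $f(1)$.

Differentiating \eqref{eq:ode}, we find $\mathcal Mf'=8$, where
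\[
 \mathcal Mh=-(1-t^2)h''-\left(\frac4t-10t\right)h'+\left(\frac4{t^2}+24\right)h.
\]
Suppose that $h\in C^2[0,1]$, $h(0)\ge0$, and $\mathcal Mh\ge0$ on $(0,1]$. Then $h\ge0$. Indeed, at a negative interior minimum we would have $\mathcal Mh<0$, and at a negative minimum at $t=1$ we would have $\mathcal Mh=6h'+28h<0$. Now
\[
 \mathcal M\left(\frac27\right)\ge8,
 \qquad
 \mathcal M\left(\frac t2-\frac{t^2}4\right)
 =\frac32+17t-\frac{23}2t^2\le\frac32+\frac{289}{46}<8.
\]
This proves the two bounds on $f'$. They give $\frac37\le f(1)\le\frac7{16}$, and integrating them over $[t,1]$ gives \eqref{eq:ode-val}.

It remains to prove that $q=(f'/t)'\le0$. The function $p=f'/t$ is smooth on $[0,1]$ and satisfies
\[
 (1-t^2)p''+\left(\frac6t-12t\right)p'-34p=-\frac8t.
\]
Hence $q(0)=-\frac43$, and
\[
 (1-t^2)q''+\left(\frac6t-14t\right)q'-\left(\frac6{t^2}+46\right)q=\frac8{t^2}.
\]
At a positive maximum of $q$ in $(0,1]$, the left-hand side would be negative. Thus $q\le0$.
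\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights} for $m=4$]
Put $a=f'(1)\in[\frac14,\frac27]$ and $b=f(1)-a=\frac12-\frac54a>0$. Extend $f$ to a $C^1$ function by setting $f(t)=at+b$ for $t>1$, and let $\psi=f/t$. This function is admissible, and $\psi>\frac14$ by \eqref{eq:ode-val} and the bounds on $a,b$.

Set $Y=3f+tf'$. From \eqref{eq:I},
\begin{equation}\label{eq:N0}
 16t^4\bigl(I(t,c)-1\bigr)
 =48t^3f-16t^4+\frac{16t^3f}{c^2}-\frac{8t^2Y}c+8ct^2(tf'-f).
\end{equation}
Define
\begin{align*}
 \chi(t)&=16t^3+8(1-5t^2)f+8t(1-t^2)f',\qquad 0\le t\le1,\\
 N(t,c)&=16t^4\bigl(I(t,c)-1\bigr)+c\,\chi(c).
\end{align*}
Then $N(c,c)=0$, and \eqref{eq:weights} is equivalent to
\begin{equation}\label{eq:N-goal}
 N(t,c)+N(t,c_0)\ge(c-c_0)\bigl(\chi(c)-\chi(c_0)\bigr).
\end{equation}

\emph{Bounds on $\chi$.} Eliminating $f''$ by \eqref{eq:ode} and using Lemma~\ref{lem:ode}, we get
\[
 \chi'=48tf-16t^2-16f'\le t+4t(1-t)^3\le t+(1-t)^2\le1.
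\]
Since $\chi(1)=16-32f(1)\ge2$, it follows that $\chi\ge1$. It also follows that the right-hand side of \eqref{eq:N-goal} is at most $(c-c_0)^2$.

\emph{The range $t\le1$.} Let $D=f-tf'-\frac12t^2f''$. Differentiating \eqref{eq:N0} gives
\begin{equation}\label{eq:dN}
 \frac{\partial_tN}{16t}
 =\left(3+\frac1{c^2}\right)tY-4t^2-\frac{3f+3tf'+\frac12t^2f''}c-cD.
\end{equation}
We claim that this factors as
\begin{equation}\label{eq:factor}
 \frac{\partial_tN}{16t}=\frac{t-c}{c^2}\,R,
 \qquad
 R=(1-c)Y+c\bigl[(1-3t)Y+4t^2\bigr]+c(t+c)D.
\end{equation}
Multiply both expressions by $c^2$ and compare powers of $c$. The coefficients of $1$, $c^2$ and $c^3$ agree identically. The coefficients of $c$ differ by
\[
 \frac{t^2}2\left[(1-t^2)f''+\left(\frac4t-8t\right)f'-16f+8t\right]=0.
\]

Lemma~\ref{lem:ode} yields
\[
 D\ge f-\frac32tf'\ge\frac{1-t}7\ge0,
 \qquad
 \frac37(1+2t)\le Y\le\frac{13}{16}+\frac t2+\frac{2t}7\le\frac{13}{16}(1+t).
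\]
Consequently,
\[
 (1-3t)Y+4t^2\ge
 \begin{cases}
 \frac17(10t^2-3t+3)\ge\frac{111}{280},&t\le\frac13,\\[0.5ex]
 \frac1{16}(25t^2-26t+13)\ge\frac{39}{100},&t\ge\frac13.
 \end{cases}
\]
Together with $Y\ge\frac37$, this shows that $R\ge\frac38$. Integrating \eqref{eq:factor} from $c$ to $t$, in either direction, we obtain
\begin{equation}\label{eq:N-lower}
 N(t,c)\ge\frac6{c^2}\int_c^ts(s-c)\,ds
 =\frac{(t-c)^2(2t+c)}{c^2}
 =\frac{2t^3}{c^2}-\frac{3t^2}c+c.
\end{equation}
Put $A=c^{-2}+c_0^{-2}$ and $B=c^{-1}+c_0^{-1}$. The minimum of $2At^3-3Bt^2$ over $t>0$ is $-B^3/A^2$. Therefore
\[
 N(t,c)+N(t,c_0)\ge c+c_0-\frac{B^3}{A^2}
 =(c-c_0)^2\,\frac{(c+c_0)(c^2+cc_0+c_0^2)}{(c^2+c_0^2)^2}.
\]
The last fraction is greater than $1$, since $0<c,c_0\le1$. This proves \eqref{eq:N-goal}. Equality forces $c=c_0$, and then $t=c$ by \eqref{eq:N-lower}.

\emph{The range $t>1$.} Here \eqref{eq:dN} reads $\partial_tN=16tP(t)$, where
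\[
 P(t)=\left(3+\frac1{c^2}\right)(3bt+4at^2)-4t^2-\frac{3b+6at}c-bc.
\]
The coefficient of $t^2$ is at least $16a-4\ge0$. Moreover,
\[
 P(1)=\frac{1-c}{c^2}\Bigl((1-c)Y(1)+c\bigl[4-2Y(1)\bigr]+c(1+c)b\Bigr)\ge0,
\]
and
\[
 P'(1)=\left(3+\frac1{c^2}\right)(3b+8a)-8-\frac{6a}c
 \ge12b+26a-8=11a-2>0.
\]
In the last line we used that the expression is increasing in $1/c\ge1$. Thus $P>0$ on $(1,\infty)$, and $N(t,c)>N(1,c)$. Hence \eqref{eq:N-goal} holds strictly.
\end{proof}

\subsection{Comparison and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The first inequality in \eqref{eq:sharp} follows from $H\ge m$. For the second, let $\psi,\chi$ be as in Lemma~\ref{lem:weights}.

The number $\int_{S_x^+}\chi(c_0)\,dv$ depends only on $m$, so we may compute it on $\B^n$. There $c=c_0=d/2$, and \eqref{eq:flux}, \eqref{eq:div-int} and \eqref{eq:weights} are all equalities. Hence
\begin{equation}\label{eq:norm}
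 \int_{S_x^+}\chi(c_0)\,dv
 =\int_{\Sph^m}\bigl(1-I(d_x/2,c)\bigr)\,dA=|\Sph^m|.
\end{equation}

For general $M$, integrate \eqref{eq:weights} over $\Sigma\times\Sigma$ with $t=d(x,y)/2$. All terms are integrable by \eqref{eq:angle} and \eqref{eq:flux}. Exchanging $x$ and $y$ exchanges $c$ and $c_0$. Using \eqref{eq:div-int}, \eqref{eq:flux} and \eqref{eq:norm}, we obtain
\begin{align}
 |\Sigma|^2
 &\le\iint_{\Sigma\times\Sigma}\left(I(d/2,c)+\frac{c\,\chi(c_0)}{d^m}\right)dA(y)\,dA(x)\notag\\
 &\le|\Sigma|\,|\Sph^m|
 -\iint_{\Sigma\times\Sigma}\psi(d/2)\,\bigl(H(y)-m\bigr)\,dA(y)\,dA(x)\notag\\
 &\le|\Sigma|\,|\Sph^m|-\frac{|\Sigma|}m\int_\Sigma(H-m)\,dA.
 \label{eq:chain}
\end{align}
Dividing by $|\Sigma|$ gives $\frac1m\int_\Sigma H\,dA\le|\Sph^m|$.
\end{proof}

\begin{proof}[Proof of the rigidity statement in Theorem~\ref{thm:sharp}]
The unit ball attains equality. Conversely, suppose that $\int_\Sigma H\,dA=m|\Sph^m|$, so that every step in \eqref{eq:chain} is an equality. Since $\psi>1/m$, we have $H\equiv m$, and hence $|\Sigma|=|\Sph^m|$.

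We may also fix $x\in\Sigma$ such that \eqref{eq:flux} is an equality and $c=c_0=d_x/2$ almost everywhere. By Lemma~\ref{lem:flux}, almost every $v\in S_x^+$ lies in $U_x$ and satisfies $J(v,s)=s^m$ on $(0,\ell(v)]$. The exit map has positive Jacobian at these $v$, so $\ell(v)=2c_0(v)$ almost everywhere.

Distinct chords from $x$ have disjoint interiors. Therefore
\[
 |M|\ge\int_{S_x^+}\int_0^{2c_0(v)}s^m\,ds\,dv=|\B^n|=\frac{|\Sigma|}n,
\]
where the double integral is the volume of $\B^n$ in polar coordinates about a boundary point. By \eqref{eq:ros}, $M$ is isometric to $\B^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
By \eqref{eq:ros} and \eqref{eq:sharp}, we have $n|M|\le|\Sigma|\le|\Sph^{n-1}|=n|\B^n|$. The equality case follows from that of \eqref{eq:ros}.
\end{proof}

The three pairs of weights belong to one family, which cannot be used in all dimensions.

\begin{remark}\label{rem:family}
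On $(0,1]$, each of our weights has the form $\psi=t^{3-m}f$, where $f$ is smooth on $[0,1]$ and
\[
 (1-t^2)f''+\left(\frac4t-(m+4)t\right)f'-4mf=-2m\,t^{m-3}.
\]
The function $\chi$ is then determined by equality in \eqref{eq:weights} at $c=c_0=t$. For $m=7$, the solution is $f=\frac16t^4+\frac7{78}t^2+\frac5{156}$. It gives $I(1,1)=\frac{105}{104}$ and hence $\chi(1)<0$, so Lemma~\ref{lem:flux} no longer applies. We make no claim for $m=6$.
\end{remark}

\section{An area bound in every dimension}\label{sec:all}

Set $\theta=\frac{m-1}m$. The Robin problem $-\bar\Delta u=1$, $\partial_\nu u+\theta u=0$ has a unique smooth solution. Its minimum is attained on $\Sigma$ and is positive by Hopf's lemma. After multiplying by a constant, we have a function $u$ and a number $\Lambda>0$ such that
\begin{equation}\label{eq:robin}
 \begin{cases}
 -\bar\Delta u=\theta\Lambda&\text{in }M,\\
 \partial_\nu u+\theta u=0&\text{on }\Sigma,\\
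 \min_Mu=u(x_0)=1&\text{for some }x_0\in\Sigma.
 \end{cases}
\end{equation}
The next lemma shows that $\Lambda$ acts as a lower Ricci bound. Its proof is the comparison of \cite{WylieYeroshkin}, adapted to a pole on the boundary; see also \cite{AntonelliXu}.

\begin{lemma}\label{lem:robin}
If $\II>g|_\Sigma$, then
\[
 |M|\le\frac12\left(\frac m\Lambda\right)^{n/2}|\Sph^n|.
\]
\end{lemma}

\begin{proof}
Let $w=\theta^{-1}\log u\ge0$ and $\tilde g=e^{2w}g$. By \eqref{eq:robin},
\[
 \bar\Delta w+\theta|\bar\nabla w|^2=-\Lambda e^{-\theta w},
 \qquad
 \partial_\nu w=-1.
\]
The second fundamental form of $\Sigma$ for $\tilde g$ is $e^w(\II-g|_\Sigma)>0$. Hence every point is joined to $x_0$ by a minimizing $\tilde g$-geodesic. The polar coordinates of $\tilde g$, with directions in $S_{x_0}^+$, therefore cover $M$ up to a null set.

Let $\varphi$ be the $\tilde g$-distance from $x_0$. We compute with respect to $g$, along the interior of a minimizing $\tilde g$-geodesic, where $\varphi$ is smooth. Write $\bar\nabla\varphi=e^wT$ with $|T|=1$. Let $h$ be the mean curvature of the level sets of $\varphi$, and put $k=h+Tw$. Then $\bar\Delta\varphi=e^wk$ and $\bar\nabla^2\varphi(T,\cdot)=e^w\,dw$, so
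\[
 |\bar\nabla^2\varphi|^2\ge e^{2w}\left(2|\bar\nabla w|^2-(Tw)^2+\frac{h^2}m\right).
\]
Bochner's formula for $|\bar\nabla\varphi|^2=e^{2w}$, together with $\Ric\ge0$, gives
\[
 \bar\Delta w\ge Tk+k\,Tw-(Tw)^2+\frac{(k-Tw)^2}m.
\]
The coefficient of $(Tw)^2$ here is $-\theta$. Thus
\begin{equation}\label{eq:riccati}
 Tk+\frac{m-2}m\,k\,Tw+\frac{k^2}m
 \le\bar\Delta w+\theta(Tw)^2\le-\Lambda e^{-\theta w}.
\end{equation}

Let $\alpha=e^{(m-2)w/m}$. Parametrize the geodesic by $s$, with $d/ds=\alpha T$ and $s=0$ at $x_0$. Let $\mathcal J\,dv$ be the $g$-area element of the level sets in polar coordinates, and put $j=(e^w\mathcal J)^{1/m}$. Then $mj'/j=\alpha k$, and \eqref{eq:riccati} becomes
\[
 \frac{mj''}j\le-\Lambda\alpha^2e^{-\theta w}
 =-\Lambda e^{(m-3)w/m}\le-\Lambda.
\]
Since $w(x_0)=0$, we have $j(0)=0$ and $j'(0)=1$. With $\omega=\sqrt{\Lambda/m}$, Sturm comparison gives $s\le\pi/\omega$ and $j\le\omega^{-1}\sin\omega s$.

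The volume element of $g$ is
\[
 \alpha\mathcal J\,ds\,dv=e^{-2w/m}j^m\,ds\,dv\le j^m\,ds\,dv.
\]
Therefore
\[
 |M|\le\frac{|\Sph^m|}2\int_0^{\pi/\omega}\left(\frac{\sin\omega s}\omega\right)^mds
 =\frac{|\Sph^n|}{2\omega^n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Replacing $g$ by $\lambda^2g$ and then letting $\lambda\uparrow1$, we may assume that $\II>g|_\Sigma$. The divergence theorem and \eqref{eq:robin} give
\[
 |\Sigma|\le\int_\Sigma u\,dA=\Lambda|M|.
\]
By \eqref{eq:ros}, it follows that $\Lambda\ge n$. Lemma~\ref{lem:robin} now yields
\[
 |\Sigma|\le\frac12\,m^{n/2}\Lambda^{1-n/2}|\Sph^n|
 \le\frac n2\left(\frac mn\right)^{n/2}|\Sph^n|,
\]
which is the first inequality in \eqref{eq:all}.

For the second, use $(m/n)^{n/2}\le e^{-1/2}$ and
\[
 \frac{|\Sph^n|}{|\Sph^{n-1}|}=\int_{-\pi/2}^{\pi/2}\cos^ms\,ds
 \le\int_{\mathbb R}e^{-ms^2/2}\,ds=\sqrt{\frac{2\pi}m}.
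\]
The middle term of \eqref{eq:all} is then at most $\sqrt{\frac{\pi n}{2em}}\,\sqrt n\,|\Sph^{n-1}|$, and $\pi n<2em$ for $n\ge4$.
\end{proof}

\end{document}
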